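# Hyperbolicity is Polynomially Dense in the Real Quadratic Family

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every parameter interval of length $\epsilon$ in the real quadratic family contains a map with an attracting cycle of period at most $C\epsilon^{-A}$, where $C$ and $A$ are absolute constants. If the interval does not lie in a renormalization window, the bound is $\epsilon^{-1/2-o(1)}$, and the exponent $1/2$ is optimal.

## 1 Fundamental concepts

### 1.1 Introduction

**Statement of the results.** Let $f_c(x)=x^2+c$ with $c\in[-2,1/4]$. The parameters with an attracting cycle are known to be dense. We bound the period needed to come within a given distance.

**Effective Density Theorem.** *There are constants $C$ and $A$ such that every interval $I\subset[-2,1/4]$ contains a parameter with an attracting cycle of period at most $C|I|^{-A}$. If $I$ is not contained in a renormalization window, the period can be taken at most $|I|^{-1/2-o(1)}$, uniformly as $|I|\to0$. The exponent $1/2$ cannot be lowered.*

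We obtain this from an estimate of gaps. Call an interval *$T$-free* if none of its parameters has an attracting cycle of period at most $T$. Put
$$\omega(T)=\exp\big(\sqrt{\log T}\,\log\log(T+2)\big)=T^{o(1)}.$$

**Main Theorem.** *There are $C,\gamma>0$ such that for every integer $T\ge1$:*

1. *every $T$-free interval has length at most $CT^{-\gamma}$;*
2. *every $T$-free interval not contained in a renormalization window has length at most $CT^{-2}\omega(T)^C$;*
3. *some $T$-free interval not contained in a renormalization window has length at least $T^{-2}/C$.*

**Derivation of the Effective Density Theorem.** Take the least $T$ for which the bound in part 1, or in part 2, is smaller than $|I|$. Then $I$ is not $T$-free. Part 3 gives the optimality. The statements pass to the family $ax(1-x)$, since the change of parameter is bi-Lipschitz for $2\le a\le4$.

**Consequences of the theorems.** The first is a closing lemma with a rate.

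**Corollary 1.** *If $f_c$ has no attracting or indifferent cycle, then for every $T$ the interval $(c,c+CT^{-\gamma})$ contains a parameter whose critical point is periodic, of period at most $T$. If $f_c$ is also non-renormalizable, $T^{-\gamma}$ can be replaced by $T^{-2+o(1)}$.*

Indeed, the Main Theorem gives a parameter $c'$ in this range with an attracting cycle of period $p\le T/2$. The hyperbolic interval containing $c'$ has a hyperbolic interval of period $2p$ attached at its left end. Neither closure contains $c$, so the center of the second interval lies in $(c,c')$.

Monotonicity of the kneading sequence [MT] turns this into a finite form of rigidity.

**Corollary 2.** *If $f_c$ and $f_{c'}$ have aperiodic kneading sequences with the same first $T$ symbols, then $|c-c'|\le CT^{-\gamma}$. If both are non-renormalizable, then $|c-c'|\le CT^{-2+o(1)}$.*

**The Main Theorem and other results.** The limit $T\to\infty$ of Corollary 2 is the uniqueness statement from which Świątek [S] derives the density of hyperbolicity. The published proofs are those of Graczyk and Świątek [GS] and of Lyubich [L1], and the non-renormalizable case is due to Yoccoz [H]. Density was later extended to smooth unimodal maps [K], to all real polynomials and smooth interval maps [KSS], and to classes of entire and circle maps [RS]. Recent work on the Mandelbrot set, such as [KKL], proves rigidity for further complex combinatorics. These theorems give no bound on the period, and we know of no earlier bound of the kind stated above.

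The closest quantitative results are Lyubich's, and we use them as input. In [L2] he shows that parapuzzle pieces shrink rapidly in terms of the number of non-central levels of the principal nest (see [ALS] for higher degree). From [L3] it follows that windows shrink exponentially in terms of the number of renormalizations. A single level, or a single renormalization, can take arbitrarily many iterates. Our contribution is the estimate in terms of the number of iterates. Part 3 is the familiar saddle-node effect, which also makes entropy flat at parabolic parameters [DM].

**Beginning of the proof.** Parts 1 and 2 follow from the next statement.

**Reduced Theorem.** *An interval $E\subset[-2,-3/4]$ which meets no renormalization window of period at most $T$ has length at most $CT^{-2}\omega(T)^C$.*

**Questions remaining.** Our $\gamma$ is not explicit. Part 3 shows that $\gamma\le2$, and we do not know whether every $\gamma<2$ works. This would require explicit lower bounds for the expansion of renormalization, for all combinatorics. We also do not prove that $I$ contains a hyperbolic interval whose length is a power of $|I|$. Degree two enters through the linear growth of moduli in Fact 1.3.

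### 1.2 Outline of the paper

The rest of Section 1 removes renormalization from the problem, reduces it to Theorem 1, and sets up the transfer of estimates to the parameter plane.

Along the principal nest, time is spent in two ways. Section 2 treats central cascades. Theorem 2 says that a cascade of length $N$ shrinks the parameter interval by a factor of about $N^{-2}$. Section 3 treats the wait for the next return after a cascade. Theorem 3 says that this wait multiplies the time by at most a power of $\log T$.

There are only $O(\sqrt{\log T})$ cascades, so the logarithms contribute $T^{o(1)}$. Section 4 multiplies the estimates together.

### 1.3 Renormalization windows

Write $f=f_c$ and $\xi_k=\xi_k(c)=f_c^k(0)$, and let $\alpha<\beta$ be the fixed points. The letters $C$, $\kappa$ and $\theta<1$ denote positive absolute constants which may change from line to line.

We recall some standard material [MS]. The renormalizable parameters form a union of disjoint closed intervals in $[-2,-3/4]$, the *windows*. The window of period 2 is $[b,-3/4]$, where $b=-1.543\ldots$. Straightening of the renormalization maps a window of period $p$ onto $[-2,1/4]$ by an increasing homeomorphism $\sigma$, which divides the period of an attracting cycle by $p$. The intervals mapped onto $[-2,1/4]$ by $\sigma^k$ are the *windows of order $k$*.

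**Fact 1.1** ([L3], Theorem 1.5 of the preprint version). *On each window of order $k$, the map $\sigma^k$ is quasisymmetric from the preimage of $[-2,0]$ onto $[-2,0]$, with a constant independent of $k$ and of the window.*

So there is $\nu>0$ such that, for an interval $F$ in a window $W$ of order $k$ with $\sigma^k(F)\subset[-2,-3/4]$,
$$|F|\le\min\big(\theta,\ C|\sigma^k(F)|^{\nu}\big)\,|W|.\tag{1}$$

**The Reduced Theorem implies part 2.** A window $W$ of period $p$ meets no other window. Therefore
$$|W|\le Cp^{-2}\omega(p)^C.\tag{2}$$

Next we claim that an $m$-free interval $[-2,c]$ has length at most $Ce^{-\kappa m}$. On it $\xi_k>0$ for $2\le k\le m$, and $\beta\ge3/2$. Hence
$$\beta-\xi_{k+1}=(\beta-\xi_k)(\beta+\xi_k)\ge\tfrac32(\beta-\xi_k),$$
while $\beta-\xi_2\ge\beta+c\ge(c+2)/2$. The claim follows.

Let $I$ be $T$-free and not contained in a window. We may take $I$ open, and then $I\subset[-2,-3/4]$. A window of period $p\le T$ ends on the right with an interval of attracting cycles of period $p$. So $I$ meets at most one such window $W$, and it does so in an interval adjacent to the left end of $W$. The Reduced Theorem applies to $I\setminus W$. The interval $\sigma(I\cap W)$ starts at $-2$ and is $\lfloor T/p\rfloor$-free. By (1), (2) and the claim,
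$$|I\cap W|\le Cp^{-2}\omega(T)^Ce^{-\kappa T/p}\le CT^{-2}\omega(T)^C.$$

**Part 2 implies part 1.** Let $[-2,1/4]=W_0\supset W_1\supset\cdots$ be the windows of successive orders which contain a $T$-free open interval $I$. Let $\pi_j$ be the total period of $W_j$. Then $\sigma^j(W_{j+1})$ is a window of period $p=\pi_{j+1}/\pi_j$. By (1) and (2),
$$|W_{j+1}|/|W_j|\le\min(\theta,Cp^{-\nu})\le p^{-\gamma}$$
for some absolute $\gamma\in(0,\nu]$. Thus $|W_j|\le3\pi_j^{-\gamma}$, and there is a last window $W_k$.

If $\pi_k>T$ we are done. Otherwise $\sigma^k(I)$ is $\lfloor T/\pi_k\rfloor$-free and lies in no window, so its length is at most $C\pi_k/T$. Now (1) gives $|I|\le C(\pi_k/T)^\nu\pi_k^{-\gamma}\le CT^{-\gamma}$.

**Proof of part 3.** At $c=-7/4$, the right end of the window of period 3, the orbit of $0$ under $f^3$ decreases to a parabolic point $x_*$. For $c=-7/4+\delta$ we have $|f^3(x)-x|\le C(\delta+(x-x_*)^2)$ on $[x_*,0]$. So the kneading sequence agrees with $(-+-)^\infty$ for at least $\kappa\delta^{-1/2}$ symbols.

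An attracting cycle of period $p\le\kappa\delta^{-1/2}-3$ would make the kneading sequence $p$-periodic. Two sequences of periods $p$ and $3$ which agree for $p+3$ symbols are equal. The kneading sequence $(-+-)^\infty$ forces a real cycle of period 3, and there is none for $c>-7/4$. Hence $(-7/4,-7/4+\kappa T^{-2})$ is $T$-free. It lies in no window, because windows are closed and disjoint. **Q.E.D.**

### 1.4 Puzzles and the principal nest

A connected subset of a topological disc $D$ is *well inside* $D$ if its hyperbolic diameter in $D$ is at most $C$. For a Jordan domain $U$ this amounts to $\operatorname{mod}(D\setminus\overline U)\ge\kappa$. By Koebe's theorem, such a set lies at a distance from $\partial D$ of at least $\kappa$ times its diameter.

**Two puzzles.** The Yoccoz puzzle is cut out by an equipotential and the rays of angles $1/3,2/3$, which land at $\alpha$. We write $P_m(x)$ for the open piece of depth $m$ containing $x$. The parapuzzle piece $\mathcal P_m$ is the component, containing the parameters under consideration, of the set where the critical value lies in a piece of depth $m$. For $m\ge2$ put $J_m=\mathcal P_m\cap[-2,b)$.

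A second puzzle is cut out by the rays of angles $1/5,\dots,4/5$, which land on the cycle $\{p_1<0<p_0\}$ of period 2. Its pieces are denoted by $\hat P_m(x)$ and $\hat{\mathcal P}_m$. It is needed only in Lemma 3.2. This cycle also serves as a substitute for the fixed point in [S].

**Fact 1.2** ([H], [R], [ALS, §3]). *Let $m\ge2$ and let $\mathcal P_m$ meet $[-2,b)$. Then $\mathcal P_m$ is a Jordan domain symmetric about the real line, and it is well inside $\mathcal P_0$. The boundaries of the pieces of depth at most $m+1$ move holomorphically over $\mathcal P_m$, respecting Böttcher coordinates. Those of depth at most 1 move over $\mathcal P_0$. When $c$ goes once around $\partial\mathcal P_m$, the critical value goes once around the boundary of its piece of depth $m$. The same holds for the second puzzle when $m\ge6$.*

The references treat the first puzzle. Their proofs use only the holomorphic motion of the initial rays over their wake, so they apply to the second. The bounds $m\ge2$ and $m\ge6$ place the piece beyond the left end of the window of period 2, respectively of the window of period 4 inside it, and so away from the root of the wake.

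By Koebe's theorem,
$$|F|\le\theta|J_m|\quad\text{if an interval }F\subset J_m\text{ is well inside }\mathcal P_m.\tag{3}$$

**The principal nest.** Put $V_0=P_3(0)$ and $d_0=3$. Let $s_n$ be the first return time of $0$ to $V_n$, and put
$$d_{n+1}=d_n+s_n,\qquad V_{n+1}=P_{d_{n+1}}(0),\qquad \Delta_n=\mathcal P_{d_{n+1}-1}.$$
Then $g_n=f^{s_n}:V_{n+1}\to V_n$ has degree two. Comparing depths gives the following rule for pieces $U,U'$ which contain $0$:
$$U\subset V_n\ \text{ and }\ f^r(U')=U,\ r\ge1\quad\Longrightarrow\quad U'\subset V_{n+1}.\tag{4}$$

The *cascade* starting at $i$ has length $N=N_i$, the least $N\ge1$ with $g_i^N(0)\notin V_{i+1}$. We write $i'=i+N_i$. Thus $V_{i+j}=g_i^{-j}(V_i)$ for $j\le N$, and up to time $Ns_i$ the critical orbit visits $V_i$ exactly at the multiples of $s_i$. Put $i_0=0$, $i_{k+1}=i_k'$ and $\mathcal N=\{i_0,i_1,\dots\}$.

**Fact 1.3** ([L1], Theorems I and III; [L2], Theorem A in the form given in §4). *For $c\in[-2,b)$ and $i=i_k$, whenever the pieces are defined,*
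$$\operatorname{mod}(V_i\setminus\overline V_{i+1})\ge\kappa,\qquad \operatorname{mod}(\Delta_i\setminus\overline\Delta_{i+1})\ge\kappa(k+1).$$

The constants are uniform because $[-2,b)$ lies in one truncated secondary limb and in one Misiurewicz wake. In [L2], $\Delta_{i+1}$ is the next principal parapuzzle piece if $N_i=1$, and the central piece of $\Delta_i$ otherwise.

We note two consequences. First, by the holomorphic motion over $\Delta_i$, the piece $V_{i+1}$ is well inside $V_i$ for every complex $c\in\Delta_{i+1}$. Second, adding the moduli gives
$$\operatorname{diam}\Delta_{i_k}\le Ce^{-\kappa k^2}.\tag{5}$$

**Further reduction of the problem.** We will prove the following.

**Theorem 1.** *Let $E\subset[-2,b)$ be an interval which meets no window of period at most $T$, and on which $\xi_T\notin\{\alpha,p_0,p_1\}$. Then $|E|\le CT^{-2}\omega(T)^C$.*

**Theorem 1 implies the Reduced Theorem.** Let $E$ be as in the Reduced Theorem, with $T\ge2$. Then $E\subset[-2,b)$, and $\xi_1,\dots,\xi_T$ do not vanish on $E$. Two parameters in $E$ with $\xi_T=\alpha$ would have the same aperiodic kneading sequence, so they coincide [GS, L1]. The same goes for $p_0$ and $p_1$. Removing at most three points leaves at most four intervals to which Theorem 1 applies.

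### 1.5 Transfer to the parameter plane

Pull a piece $P_m(\xi_k)$ back along the critical orbit. A time $j$ with $1\le j<k$ is *critical* if the pull-back $P_{m+k-j}(\xi_j)$ contains $0$. The map $f^{k-1}:P_{m+k-1}(c)\to P_m(\xi_k)$ has degree $2^r$, where $r$ is the number of critical times.

The next lemma is a form of the method of Shishikura and Lyubich ([R], [L2]). It holds for both puzzles.

**Lemma 1.1.** *Suppose that $P=P_m(\xi_k)$ has at most three critical times. Suppose that $\partial P$ and a point $z\in P$ move holomorphically over a disc in which $\mathcal P=\mathcal P_{m+k-1}$ is well inside. Let $F\subset\mathcal P$ be connected, and let the hyperbolic distance in $P$ from $\xi_k$ to $z$ be at most $\eta$ for all $c\in F$. Then the hyperbolic diameter of $F$ in $\mathcal P$ is bounded in terms of $\eta$. It is at most $C\eta^\kappa$ if $\eta\le1$.*

**Proof.** Extend the motion to a motion $h_c$ of the plane [Sl], with base point in $\mathcal P$. For $c\in\mathcal P$ the maps $h_c$ are $K$-quasiconformal, with $K$ absolute. Hence $\Psi(c)=h_c^{-1}(\xi_k(c))$ is $K$-quasiregular on $\mathcal P$, by the transversal quasiconformality of holomorphic motions [L2, §2]. By Fact 1.2, $\Psi:\mathcal P\to P$ is proper of degree at most 8.

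Uniformize $P$ so that $z$ becomes $0$. Then $\Psi$ is a $K$-quasiconformal homeomorphism followed by a Blaschke product $B$ of degree at most 8.

Quasiconformal homeomorphisms of discs are uniformly continuous in the hyperbolic metrics, and Hölder at small distances. So $|\Psi|\le\rho$ on $F$, where $\rho<1$ depends only on $\eta$, and $\rho\le C\eta^\kappa$. Where $|B|\le\rho$, some factor of $B$ has modulus at most $\rho^{1/8}$. Thus $\{|B|\le\rho\}$ is covered by eight hyperbolic balls of radius $2\operatorname{artanh}\rho^{1/8}$. Since $F$ is connected, the claim follows. **Q.E.D.**

**Lemma 1.2.** *Let $i\in\mathcal N$, $\xi_k\in V_{i+1}$ and $k+d_i\ge d_{i+2}$. If the pull-back of $V_i$ from time $k$ has at most three critical times, then $\mathcal P_{k+d_{i+1}-1}$ is well inside $\mathcal P_{k+d_i-1}$.*

**Proof.** We have $\mathcal P_{k+d_i-1}\subset\Delta_{i+1}$, which is well inside $\Delta_i$. Apply Lemma 1.1 with $P=V_i$, $z=0$ and the motion over $\Delta_i$. **Q.E.D.**

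## 2 Central cascades

**Theorem 2.** *Let $i\in\mathcal N$, let $J=\Delta_i\cap[-2,b)$, and let $F\subset J$ be an interval. Suppose that for every $c\in F$ the cascade starting at $i$ is finite, of length at least $N$. Then*
$$N\le C\log(2s_i)+C\big(|J|/|F|\big)^{1/2}.$$

### 2.1 Normalization

Write $g=g_i$ and $s=s_i$. We may assume $N\ge4$, so that $F\subset\Delta_{i+3}$. Lemma 1.2 with $k=3s$ shows that $\Delta_{i+3}$ is well inside $\Delta_{i+2}$.

For $c\in\Delta_{i+2}$, rescale the dynamical plane by the factor $Df^{s-1}(c)$, keeping the names of the pieces. Then $g$ becomes
$$G(z)=t+\phi(z^2),\qquad\phi(0)=0,\quad\phi'(0)=1,$$
where $t\in V_{i+2}$ and $\phi$ is univalent on $\{z^2:z\in V_{i+1}\}$. The piece $V_{i+2}$ is well inside $V_{i+1}$, and $V_{i+3}$ is well inside $V_{i+2}$. By Koebe's theorem,
$$|\phi(z^2)|\asymp|z|^2\quad\text{for }z\in V_{i+2}.\tag{6}$$
Since $G(V_{i+2})\supset V_{i+2}$, it follows that $\operatorname{diam}V_{i+2}\ge\kappa$.

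The two fixed points $x_1,x_2$ of $G$ lie in $V_{i+2}$. By (6) they are bounded when $t$ is. We use two holomorphic functions on $\Delta_{i+2}$:
$$u=(x_1-x_2)^2,\qquad w=\frac{\phi(t^2)}{t}=\frac{G^2(0)}{G(0)}-1.$$
By (6), $|w|\asymp|t|$.

**The two types.** For real $c$, the map $G$ is even and increasing on the positive axis. If the cascade is finite, there are two possibilities.

- *Saddle-node type.* The fixed points are not real, and $G(x)>x$ on $V_{i+1}\cap\mathbb R$. Every real point leaves $V_{i+1}$ no later than $0$ does.
- *Ulam–Neumann type.* Here $x_1<0<x_2$ and $t<-x_2$, since otherwise $[-x_2,x_2]$ would be invariant. Every real point with $|x|\ge|t|$ leaves $V_{i+1}$ no later than $t$ does.

The sign of $u$ tells the types apart, so the type is constant on $F$. In both types $y_k=|G^k(0)|$ increases along the cascade, and $G^k(0)\in V_{i+2}$ for $k\le N-2$.

### 2.2 Estimates in the dynamical plane

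For $c\in F$ and $1\le k\le N-2$, (6) gives $y_{k+1}\ge\kappa y_k^2-y_k$. So there is an absolute $R$ such that $y_k>R$ implies $y_{k+1}\ge y_k^{3/2}$. Also $y_k\le4^s$. Hence there is an integer
$$M\ge N-C\log(2s),\qquad M\le N-2,$$
such that $y_k\le R$ for all $1\le k\le M$ and $c\in F$. We may assume $M\ge4$. In particular $|t|\le R$ on $F$.

**Lemma 2.1.** *On $F$ we have $|u|\le CM^{-2}$ in the saddle-node type, and $|w+2|\le Ce^{-\kappa M}$ in the Ulam–Neumann type.*

**Proof.** Take a large absolute $R'>R$. On the boundary of $V_{i+2}\cap\{|z|<R'\}$ we have $|G(z)-z|\ge\kappa$. On the circle this follows from (6). On $\partial V_{i+2}$ it holds because $G(z)\in\partial V_{i+1}$. The quotient of $G(z)-z$ by $(z-x_1)(z-x_2)$ has no zeros, so the minimum principle gives
$$|G(z)-z|\ge\kappa|z-x_1|\,|z-x_2|\quad\text{for }z\in V_{i+2},\ |z|\le R.\tag{7}$$

In the saddle-node type write $x_{1,2}=\rho\pm\sqrt{-1}\,\delta$, with $0<\delta\le C$. By (7), the increasing sequence $G^k(0)$, $k\le M$, spends at most $C/\delta$ steps within $\delta$ of $\rho$. It spends at most $2+C/(2^j\delta)$ steps at a distance between $2^j\delta$ and $2^{j+1}\delta$. Summing over $j\le\log_2(C/\delta)$ gives $M\le C/\delta$. Since $|u|=4\delta^2$, this is the claim.

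In the Ulam–Neumann type $\phi(x_2^2)=x_2-t\ge2x_2$, so $x_2\ge\kappa$ by (6). Then (7) gives $y_{k+1}-x_2\ge(1+\kappa)(y_k-x_2)$ for $1\le k<M$. Therefore
$$|w+2|=\frac{y_2-y_1}{y_1}\le\frac{y_2-x_2}{x_2}\le Ce^{-\kappa M}.$$
**Q.E.D.**

### 2.3 Proof of Theorem 2

**A domain on which $t$ is bounded.** By Fact 1.2 and the argument principle, $t$ has exactly one zero $c_0$ in $\Delta_{i+2}$. It is simple and lies in $\Delta_{i+3}$. The same is then true of $w$.

On the annulus $\Delta_{i+2}\setminus\overline\Delta_{i+3}$ neither $G(0)$ nor $G^2(0)$ vanishes, so $w$ omits $0$ and $-1$. The core geodesic $\Gamma$ of this annulus has bounded hyperbolic length. Let $R_1$ be an absolute bound for $|w|$ on $F$. By Schottky's theorem, either $|w|\le C$ on all of $\Gamma$, or $|w|>2R_1$ on all of $\Gamma$.

In the first case let $\Omega$ be the disc bounded by $\Gamma$. In the second case let $\Omega$ be the part of that disc where $|w|<2R_1$. By Rouché's theorem $w$ maps this part conformally onto a round disc. In both cases $\Omega$ is a topological disc on which $w$, $t$ and $u$ are bounded, and $F\cup\{c_0\}$ has bounded hyperbolic diameter in $\Omega$.

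**The saddle-node type.** We first show that $u$ has exactly one zero inside $\Gamma$. For $c\in\Gamma$, the set $G^{-1}(V_{i+3})$ consists of two discs, each compactly contained in $V_{i+3}$ and mapped conformally onto it. Each contains one fixed point and one zero of $G$. Slide each fixed point to that zero along the hyperbolic geodesic of its disc. This deforms $u|_\Gamma$, through nonvanishing functions, into $4\phi^{-1}(-t)$. The last function is holomorphic on $\Delta_{i+2}$, and its only zero is a simple one at $c_0$. So $u$ has winding number one on $\Gamma$.

At $c_0$ one fixed point is $0$, and the other has modulus at least $\kappa$ by (6). Thus $|u(c_0)|\ge\kappa$. On $\Omega\cong\mathbb D$ write $u=Be$, where $B$ is one Blaschke factor or $1$, and $e$ is bounded and has no zeros. Harnack's inequality gives $|e|\ge\kappa$ on $F$. By Lemma 2.1, $|B|\le CM^{-2}$ on $F$. Hence the hyperbolic diameter of $F$ in $\Omega$ is at most $CM^{-2}$.

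**The Ulam–Neumann type.** The function $w+2$ is bounded on $\Omega$ and equals $2$ at $c_0$. By Jensen's formula it has a bounded number of zeros in a fixed hyperbolic neighborhood of $F\cup\{c_0\}$. Dividing them out as above, and using Lemma 2.1, we find that the hyperbolic diameter of $F$ in $\Omega$ is at most $Ce^{-\kappa M}\le CM^{-2}$.

**Conclusion.** The right end of $J$ is not in $\Omega$. So Koebe's theorem gives $|F|\le CM^{-2}|J|$ in both types, which proves Theorem 2. **Q.E.D.**

## 3 Waiting for the next return

In Sections 3 and 4, $E$ is as in Theorem 1. We may assume that $T$ is large and $|E|\ge T^{-2}$. Put
$$L=\log T,\qquad H=\lfloor T/10\rfloor.$$
The interval $E$ lies in a single parapuzzle piece of each depth less than $T$, in both puzzles. The signs of $\xi_1,\dots,\xi_T$ are constant on $E$. So all the combinatorial data used below are the same for every $c\in E$. By (5), at most $C\sqrt L$ indices $i\in\mathcal N$ satisfy $d_{i+1}\le H$.

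**Theorem 3.** *If $n\in\mathcal N$ and $d_n\le H$, then $\min(s_n,H)\le CL^3d_n$.*

Fix such an $n$, and write $d=d_n$ and $\tau=\min(s_n-1,H)$. We may assume $\tau\ge d$. The points $\xi_1,\dots,\xi_\tau$ lie outside $V_n$. We will find many times at which Lemma 1.1 applies, and each will shrink the parameter interval by a definite factor.

### 3.1 Counting critical times

The counting follows Branner, Hubbard and Yoccoz [BH, H]. A critical time $j$ of a pull-back from a time $k\le\tau$ satisfies
$$j>k-d,\tag{8}$$
since otherwise $\xi_j$ would lie in $V_n$.

Let $i\in\mathcal N$ with $i+1<n$, so that $i'\le n$. A *stay at level $i$* is a maximal progression of times in $[1,\tau]$, with difference $s_i$, at which the orbit is in $V_{i+1}$. Its first time is its *entry*. Pulling back from an entry is the device behind the favorite child of [AKLS].

**Lemma 3.1.** *Let $k\le\tau$ and $\xi_k\in V_{i+1}$. Suppose that the orbit does not visit $V_{i'+1}$ at any positive time in $(k-d,k)$. If $N_i\le3$, or if $k$ is an entry, then the pull-back of $V_i$ from time $k$ has at most three critical times.*

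**Proof.** Let $j_1>j_2>\cdots$ be the critical times, and $U_1,U_2,\dots$ the corresponding pieces. By (8) no $U_r$ is contained in $V_{i'+1}$, and by (4) $U_r\subset V_{i+r}$. So there are at most $N_i$ critical times.

Let $k$ be an entry. We have $\xi_{k-j_1}\in V_i$. If $k-j_1<N_is_i$, then $k-j_1=rs_i$ for some $r<N_i$, and $U_1=V_{i+r}$. This gives $\xi_{k-s_i}\in V_{i+1}$, which is impossible for an entry. Hence $k-j_1\ge N_is_i$ and $U_1\subset V_{i'}$. By (4) there is no second critical time. **Q.E.D.**

### 3.2 Runs near the fixed point

The fixed point $\alpha$ lies on the boundary of the first puzzle. For orbits which linger near it we use the second.

**Lemma 3.2.** *A run of consecutive times in $[1,\tau]$ with $\xi_k<0$ has length at most $C(d+L)$.*

**Proof.** Put $Q_m=\hat P_m(\alpha)$ for $m\ge1$. Then $Q_1\cap\mathbb R=(p_1,-p_0)$, no $Q_m$ contains $0$, and $f:Q_{m+1}\to Q_m$ is conformal. Also $\overline Q_3\subset Q_1$. By the Schwarz lemma and compactness of $[-2,b]$, the hyperbolic diameter of $Q_m$ in $Q_1$ is at most $Ce^{-\kappa m}$ for $m\ge3$.

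If $x$, $f(x)$ and $f^2(x)$ are negative, then $x\in Q_1$. So a run of length $r+2$ starting at $k$ gives $\xi_k\in Q_r$. Let $r(k)$ be the largest $r\le H$ with $\xi_k\in Q_r$, or $0$ if there is none. It suffices to bound $r(k)$ for $k\le\tau$.

*Claim. If $6\le m\le r(k)$ and the pull-back of $Q_m$ from time $k$ has no critical time, then $r(k)\le m+CL$.*

Apply Lemma 1.1 to $Q_1$ at time $k+m-1$, with $z=\alpha$, $F=E$ and the motion over $\hat{\mathcal P}_0$. Since $\xi_{k+m-1}\in Q_{r(k)-m+1}$, we obtain $|E|\le Ce^{-\kappa(r(k)-m)}$. As $|E|\ge T^{-2}$, the Claim follows.

We first bound $r(d)$. Suppose $r(d)\ge2d$, and suppose that the pull-back of $Q_{2d}$ from time $d$ has a critical time $j<d$. Then $f^j$ maps $\hat P_m(0)$ onto $\hat P_{m-j}(0)$ for $j\le m\le3d$. Choose a multiple $k$ of $j$ with $d\le k<2d$. Then $\xi_k$ lies both in $\hat P_{3d-k}(0)$ and in $f^{k-d}(Q_{2d})=Q_{3d-k}$. This is impossible, since $0\notin Q_{3d-k}$. By the Claim, $r(d)\le2d+CL$.

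Now let $k\le\tau$ and $m=r(d)+d+6$, and suppose $r(k)\ge m$. Suppose that $j$ is a critical time for the pull-back of $Q_m$ from time $k$. Then $\hat P_m(0)$ contains the real segment from $0$ to $\xi_j$. As $\xi_j\notin V_n$, this segment contains a point of $\partial V_n$, which $f^d$ maps to $\alpha$. So $\xi_d\in Q_{m-d}$, contradicting the definition of $r(d)$. By the Claim, $r(k)\le m+CL\le C(d+L)$. **Q.E.D.**

### 3.3 Stays in a cascade

**Lemma 3.3.** *Let $i\in\mathcal N$, $i+1<n$ and $N_i\ge4$. Then every stay at level $i$ spans a time of at most $CLd$.*

**Proof.** Write $g=g_i$, $s=s_i$ and $N=N_i$, and note that $Ns\le d$. If the cascade has saddle-node type, a stay has at most $N$ elements. The same is true if $i'=n$, because $V_{i'}$ is not visited. So assume Ulam–Neumann type and $i'<n$. Then $s_{i'}\le d$.

*The motion.* Let $k_0$ be the first visit to $V_{i+1}$ after time $Ns$. It is an entry, and $k_0\le s_{i'}$. Put $\mathcal P'=\mathcal P_{k_0+d_i-1}$. By Lemmas 3.1 and 1.2, $\Delta_{i'}$ is well inside $\mathcal P'$.

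The pull-back of $V_i$ from time $k_0$ to time $Ns$ contains $\xi_{Ns}\notin V_{i+1}$. By (4) it does not contain $0$, so it is disjoint from $V_{i+1}$. Thus $g^N(0)\notin V_{i+1}$ throughout $\mathcal P'$. Consequently the Julia set $X\subset V_{i'}$ of $g$ is a Cantor set which moves holomorphically over $\mathcal P'$. So does $\partial V_{i'}$, since $d_{i'}\le k_0+d_i$.

*A time with univalent pull-back.* Let $k$ be the first time of the stay which comes at least $d$ after its entry. Suppose that the stay continues for $r+N$ further steps. Then $\xi_k\in V_{i'}$.

By (4) and (8), a critical time for the pull-back of $V_{i'}$ from time $k$ would be a visit to $V_{i'+1}$ during the stay. It would be one of the times of the stay, since the orbit meets $V_i$ at no other time in this span. But $g^N(V_{i'+1})$ is a piece of depth at least $d_{i+1}$ containing $\xi_{Ns}$, so it is disjoint from $V_{i+1}$. The stay would therefore end within $N$ steps of that visit. So there is no critical time.

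*The distance to $X$.* Let $c\in E$. The piece $V_{i+1}$ is well inside $V_i$ and contains the critical value of $g$. The Straightening Theorem [DH] gives a real-symmetric $K$-quasiconformal map $\psi$ on $V_{i+1}$, with $K$ absolute, which conjugates $g|_{V_{i+2}}$ to $q(x)=x^2-a$ with $a>2$. (For uniformity, first replace $V_i$ by a hyperbolic ball of bounded radius in which $V_{i+1}$ is well inside. The fundamental annulus is then bounded by uniform quasicircles.)

The points $\psi(\xi_{k+js})$, $0\le j\le r$, lie in $[-a,a]$, since any other real point leaves no later than the critical value. Where $x$ and $q(x)$ lie in $(-a,a)$, the map $q$ expands the metric $|dx|/\sqrt{a^2-x^2}$ by the factor
$$2\sqrt{\frac{a^2-x^2}{2a-x^2}}\ \ge\ \sqrt{2a}.$$
Choose $z\in X$ whose $g$-itinerary agrees with that of $\xi_k$ for $r$ steps, using the same itinerary for all $c\in E$. Then
$$|\psi(\xi_k)-\psi(z)|\le\pi a(2a)^{-r/2}.$$

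The set $\psi(V_{i+3})$ contains $0$, $-a$ and $\psi(X)$, and it is well inside $\psi(V_{i+2})$. So $\psi(V_{i+2})$ contains the $\kappa a$-neighborhood of $\psi(X)$, on which $|q'|\le Ca$. Hence $\psi(V_{i'})$ contains the $a(Ca)^{-N}$-neighborhood of $\psi(X)$.

If $r\ge CN$, the hyperbolic distance from $\psi(\xi_k)$ to $\psi(z)$ in $\psi(V_{i'})$ is therefore at most $Ce^{-\kappa r}$. By quasiconformality, a bound of the same form holds for $\xi_k$ and $z$ in $V_{i'}$.

*Conclusion.* Since $k\ge d\ge s_{i'}$, we have $\mathcal P_{k+d_{i'}-1}\subset\Delta_{i'}$. Lemma 1.1, with $P=V_{i'}$, $F=E$ and the motion over $\mathcal P'$, gives $|E|\le Ce^{-\kappa r}$. Thus $r\le C(N+L)$, and the stay spans at most $d+C(N+L)s\le CLd$. **Q.E.D.**

### 3.4 Proof of Theorem 3

Choose $\ell\le CLd$ which exceeds the bounds of Lemmas 3.2 and 3.3 by more than $d$. Cut $[1,\tau]$ into consecutive segments of length $\ell$, discarding a remainder.

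The *height* of a segment is the largest $h$ such that the orbit visits $V_{i_h+1}$ during it, or $-1$ if there is no such $h$. Heights are at most $C\sqrt L$. So among any $C\sqrt L$ consecutive segments there are two adjacent ones, $S$ followed by $S'$, such that the height of $S$ does not exceed that of $S'$. We claim that for such a pair
$$|J_{\max S'+d}|\le\theta\,|J_{\min S+1}|.\tag{9}$$

**The height of $S'$ is $h\ge0$.** Put $i=i_h$. Then $i+1<n$, and $V_{i'+1}$ is not visited during $S\cup S'$. Take a visit to $V_{i+1}$ in $S'$. Let $k$ be this visit if $N_i\le3$, and the entry of its stay otherwise. By Lemma 3.3, $k>\min S+d$.

Lemma 3.1 applies at time $k$. So does Lemma 1.2, because $k>d\ge d_{i+2}$. By (3), $|J_{k+d_{i+1}-1}|\le\theta|J_{k+d_i-1}|$, which implies (9).

**The height of $S'$ is $-1$.** Now $V_1$ is not visited during $S\cup S'$. By Lemma 3.2 there are $k,k+1\in S'$ with $\xi_{k+1}>0$.

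Pull back $P=P_1(\xi_k)$ from time $k$. The second critical piece has depth at least 3, so it lies in $V_0$. By (4) a third would lie in $V_1$, which (8) excludes. So there are at most two critical times.

For $c\in J_{k+3}$, the point $\xi_{k+1}$ lies in $V_0$ or to the right of it. The left end of $V_0\cap\mathbb R$ exceeds $\alpha$ by at least $\kappa$, uniformly on $[-2,b)$. Hence
$$\xi_k^2-\alpha^2=\xi_{k+1}-\alpha\ge\kappa,\qquad|\xi_k|\le\beta.$$
Thus $P$ contains one of the points $\pm\beta$. By compactness of $[-2,b]$, this point is at a bounded hyperbolic distance from $\xi_k$ in $P$. Lemma 1.1, with the motion over $\mathcal P_0$, shows that $J_{k+3}$ is well inside $\mathcal P_k$. By (3), $|J_{k+3}|\le\theta|J_k|$, and (9) follows again.

**Conclusion.** By (9), the length of $J_m$ decreases by the factor $\theta$ each time $m$ increases by $C\sqrt L\,\ell$, as long as $m\le\tau$. Since $|J_\tau|\ge|E|\ge T^{-2}$, this happens at most $CL$ times. Therefore $\tau\le CL^{5/2}d$. **Q.E.D.**

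## 4 Proof of Theorem 1

Let $i_0,\dots,i_{l-1}$ be the indices $i\in\mathcal N$ with $d_{i+1}\le H$. We have seen that $l\le C\sqrt L$. If $l=0$, Theorem 3 with $n=0$ gives $H\le CL^3$, which is false for large $T$. So $l\ge1$. Put
$$F_k=\Delta_{i_k}\cap[-2,b)\quad(k<l),\qquad F_l=E.$$
For $k<l-1$ let $n_k=N_{i_k}$. For $k=l-1$ let $n_k$ be the smaller of $N_{i_k}$ and $\lceil H/s_{i_k}\rceil$, which is the same for all $c\in E$.

For every $c\in F_{k+1}$, the cascade starting at $i_k$ has length at least $n_k$, and it is finite. Finiteness is clear for $k<l-1$. For $k=l-1$, an infinite cascade would place $c\in E$ in a window of period at most $s_{i_k}\le T$. So Theorem 2 gives
$$n_k\le CL\,\big(|F_k|/|F_{k+1}|\big)^{1/2}.$$

Put $D_0=3$ and $D_{k+1}=d_{i_k}+n_ks_{i_k}$, so that $D_k=d_{i_k}$ for $k<l$. By Theorem 3,
$$D_{k+1}\le CL^3n_kD_k.$$

If $D_l\le H$, the last cascade has been counted in full and $D_l=d_{i_l}$. By the choice of $l$ we then have $d_{i_l}+s_{i_l}>H$, and Theorem 3 gives $H\le CL^3D_l$. This inequality is trivial when $D_l>H$.

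Multiplying the estimates, we obtain
$$H\le(CL^4)^{\,l+1}\prod_{k<l}\Big(\frac{|F_k|}{|F_{k+1}|}\Big)^{1/2}\le(CL^4)^{\,l+1}\,|E|^{-1/2}.$$
Since $H=\lfloor T/10\rfloor$ and $l\le C\sqrt L$, this says that $|E|\le CT^{-2}\omega(T)^C$. Theorem 1 is proved, and with it the Reduced Theorem and the Main Theorem. **Q.E.D.**
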